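\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\def\cA{\mathcal A}\def\cB{\mathcal B}\def\cG{\mathcal G}\def\cH{\mathcal H}
\def\cR{\mathcal R}\def\cT{\mathcal T}\def\cU{\mathcal U}\def\cV{\mathcal V}
\def\cW{\mathcal W}\def\cY{\mathcal Y}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\title{\bf The Optimal Convergence Order of Oscillation Preserving Methods for Integral Equations of Chaotic Scattering}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Oscillation preserving methods approximate the solution of an oscillatory integral equation by splines multiplied by finitely many known oscillatory functions. When a scatterer traps rays, the solution contains infinitely many phases, and it has not been known what accuracy such methods can reach uniformly in the wavenumber. We determine the optimal exponent for the scattering of a plane wave by several smooth strictly convex sound-soft obstacles in the plane, no three of which meet one line. Let $2\delta$ be the Hausdorff dimension of the trapped set of the billiard map. For every $\gamma<(1-\delta)/(2\delta)$ we construct a method with $O(N)$ unknowns whose $L^2$ error is $O(N^{-\gamma})$, uniformly in the wavenumber and in the direction of incidence. The obstacles may shadow one another, and no pressure condition is imposed. We then prove that the exponent is optimal. If there are at least three obstacles and a non-grazing incident ray is trapped, then the least error attainable with any $N$ phases in the high frequency limit has the exact order $N^{-(1-\delta)/(2\delta)}$.
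\end{abstract}

\section{Introduction}

This paper deals with the Fredholm integral equation of the second kind that describes the scattering of a plane wave by several convex obstacles in the plane. Its kernel, its right hand side and its solution all oscillate with the wavenumber $\kappa$. Since a ray may bounce between the obstacles forever, the solution is a superposition of infinitely many waves. We ask how small the error can be made with $N$ unknowns when the bound has to hold for all $\kappa$ at once.

The question comes from the work of Wang and Xu \cite{WX} on the model kernel $K(s,t)e^{i\kappa|s-t|}$. By studying iterated integral operators, they showed that the solution is a combination of $1$ and $e^{\pm i\kappa s}$ with non-oscillatory amplitudes, and on this structure they based an oscillation preserving Galerkin method. Their model was meant as a first step toward the equations of acoustics and electromagnetics. For those equations one has to decide whether the solution still has a finite oscillatory structure, and which order of convergence is possible uniformly in $\kappa$.

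In the scattering literature such methods are called hybrid numerical-asymptotic methods \cite{CGLS}. For one smooth convex obstacle, the number of unknowns needed for a fixed accuracy was reduced to a small power of $\kappa$ in \cite{DGS} and to an arbitrarily small power in \cite{EE}. A power of $\log\kappa$ suffices for convex polygons \cite{CL} and for some nontrapping nonconvex polygons \cite{CHLT}. A polygon coupled with small obstacles was treated in \cite{GCLM}. All of these methods use a fixed finite list of phases.

For several convex obstacles, Geuzaine, Bruno and Reitich \cite{GBR} proposed to compute the terms of the multiple scattering series one at a time. The asymptotic expansion of each term, and the decay of the leading coefficients along periodic orbits, were obtained in \cite{ER,ABER}; see also \cite{BER,BE}. Galerkin methods for the individual terms were analyzed in \cite{EAB}. These results fix the number of reflections before letting $\kappa$ grow, and the theory assumes that no obstacle casts its shadow on another. We know of no published bound for the error in the full solution that is uniform in $\kappa$, even for two obstacles.

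Several of our tools come from the theory of resonances. Ikawa \cite{Ik} controlled the phases and amplitudes of repeatedly reflected waves, and Nonnenmacher and Zworski \cite{NZ} propagated such waves for times of order $\log\kappa$. Ingremeau \cite{In} expanded scattered plane waves in series of them, on manifolds without boundary. These works assume a pressure condition, which makes the amplitudes absolutely summable. The grouping of rays at the scale of one wavelength underlies the fractal Weyl bounds of \cite{NSZ}. We rely on two deep results: the description of grazing by Melrose and Taylor \cite{MT}, and the resolvent estimate of Vacossin \cite{V1,V2}, which needs no pressure condition.

Let $2\delta\in[0,2)$ be the Hausdorff dimension of the trapped set of the billiard map. The pressure condition reads $\delta<1/2$, and we do not assume it. The paper contains three results. First, we describe the oscillation of the solution for every direction of incidence, including the penumbrae that one obstacle casts on another (Theorem \ref{T:structure}). Almost orthogonality of the reflected waves takes the place of absolute summability. Second, we construct an approximation $y_N$ of the solution $y$, with $O(N)$ unknowns, such that
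\[
\sup_{\kappa\ge2}\|y-y_N\|_{L^2}\le C_\gamma N^{-\gamma}
\quad\text{for any prescribed}\quad \gamma<\gamma_*:=\frac{1-\delta}{2\delta}
\]
(Theorem \ref{T:method}). Third, we show that $\gamma_*$ is optimal. If $\delta>0$ and a non-grazing incident ray is trapped, then no choice of $N$ phases gives an error below $cN^{-\gamma_*}$ as $\kappa\to\infty$, however finely the amplitudes are resolved (Theorem \ref{T:lower}). For two obstacles $\delta=0$, and every algebraic order is attained. For three or more, the solution has in general no finite oscillatory structure, and the order is decided by the dimension of the trapped set.

We measure the size of a method by its number of unknowns. The cost of assembling its matrix is not analyzed, and no numerical experiments are reported.

The remaining seven sections are arranged as follows. Section 2 states the equation and the known results that we use. Sections 3 and 4 study the phases and the kernels of the iterated integral operators. Sections 5 and 6 describe the oscillation of the multiple scattering iterates and of the solution. The method is analyzed in Section 7, and its optimality is proved in Section 8.

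\section{The Oscillatory Integral Equation of Multiple Scattering}

In this section we state the equation and rewrite the interaction between the obstacles in terms of plane waves.

Let $\Omega_1,\dots,\Omega_J\subset\mathbb R^2$, $J\ge2$, be disjoint compact convex sets whose boundaries $\Gamma_j$ are $C^\infty$ curves of positive curvature. Let $\Gamma:=\bigcup_j\Gamma_j$, let $\nu$ be the outward normal, and let $\ell_0$ be the least distance between two obstacles. Our only further assumption is the no-eclipse condition
\begin{equation}\label{NE}
\Omega_k\cap\operatorname{conv}(\Omega_j\cup\Omega_l)=\emptyset,\qquad k\notin\{j,l\},
\end{equation}
which says that no line meets three obstacles.

We identify a direction $\omega=\omega(\alpha):=(\cos\alpha,\sin\alpha)$ with its angle and write $\omega':=d\omega/d\alpha$. The line $\{x:x\cdot\omega'(\alpha)=\xi\}$ has direction $\alpha$ and impact parameter $\xi$. It meets $\Omega_k$ when $\xi$ lies in an interval $P_k(\alpha)=[\xi_k^-(\alpha),\xi_k^+(\alpha)]$.

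Let $\kappa\ge2$, and let $U$ be the total field produced by the incident wave $U^{\rm inc}(x):=e^{i\kappa x\cdot\omega(\theta)}$. Thus $\Delta U+\kappa^2U=0$ outside the obstacles, $U=0$ on $\Gamma$, and $U-U^{\rm inc}$ is outgoing. Put $\Phi(x,t):=\frac i4H_0^{(1)}(\kappa|x-t|)$ and $\cB:=\kappa^{-1}\partial_\nu-i$. Then $y:=\kappa^{-1}\partial_\nu U$ is the unique solution in $L^2(\Gamma)$ of the combined field equation \cite{CGLS}
\begin{equation}\label{eq}
(\cA y)(x):=\frac12y(x)+\int_\Gamma\big(\partial_{\nu(x)}\Phi(x,t)-i\kappa\Phi(x,t)\big)y(t)\,dt=f(x),\qquad f:=\cB U^{\rm inc}.
\end{equation}
We denote by $\cA_j$ the same operator for $\Omega_j$ alone. Functions on $\Gamma_j$ are extended to $\Gamma$ by zero.

Throughout, $\|\cdot\|$ is an $L^2$ norm or the corresponding operator norm, and $h:=\kappa^{-1/2}$. Positive constants $C,c$ are independent of $\kappa$, of $\theta$ and of the words defined below, and $A\asymp B$ means $cB\le A\le CB$. A family of functions is \emph{bounded in $C^\infty$} if each derivative is bounded by such a constant. The symbol $\partial^p$ stands for any derivative of order $p$.

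\begin{proposition}\label{P:stab}
We have $\|\cA\|\le C\kappa^{1/2}$, $\|\cA_j^{-1}\|\le C$ and $\|\cA^{-1}\|\le C\log\kappa$.
\end{proposition}

The first two bounds can be found in \cite{CGLS,CM}. For the third, Vacossin \cite{V2} proved under \eqref{NE} that the cut-off Dirichlet resolvent is polynomially bounded in a strip below the real axis. As in \cite{Bu}, this gives the $L^2$ bound $C\kappa^{-1}\log\kappa$ on the real axis. By \cite{CSGS}, for a $C^\infty$ obstacle a resolvent bound $K(\kappa)/\kappa$ implies $\|\cA^{-1}\|\le CK(\kappa)$.

\begin{proposition}[Melrose and Taylor \cite{MT}]\label{P:MT}
Write $\cA_j^{-1}\cB e^{i\kappa x\cdot\omega(\alpha)}=e^{i\kappa x\cdot\omega(\alpha)}V_j(x,\alpha)$. For derivatives in $(x,\alpha)$,
\begin{equation}\label{MT}
|\partial^pV_j|\le C_p\big(\kappa^{-1/3}+|\omega\cdot\nu|\big)^{1-p},\qquad V_j=2i\min\{\omega\cdot\nu,0\}+O(\kappa^{-1/3}).
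\end{equation}
For fixed $c_0>0$ we have, with all derivatives, $V_j=2i\,\omega\cdot\nu+O(\kappa^{-1})$ where $\omega\cdot\nu\le-c_0$, and $V_j=O(\kappa^{-\infty})$ where $\omega\cdot\nu\ge c_0$.
\end{proposition}

Near $\omega\cdot\nu=0$ these estimates are read off from the expansion
\[
V_j\sim\sum_{p,r\ge0}\kappa^{-1/3-2p/3-r}b_{pr}\Psi^{(p)}(\kappa^{1/3}Z)
\]
of \cite{MT}; see also \cite{DGS}. Here $b_{pr}$ and $Z$ are smooth in $(x,\alpha)$, $Z$ is a positive multiple of $-\omega\cdot\nu$, and $\Psi$ is a classical symbol of order one that decreases rapidly at $-\infty$.

We shall also use the method of stationary phase \cite[Section 7.7]{H1} and H\"ormander's theorem \cite{H2}. The latter says that an operator with kernel $e^{i\kappa F(x,\alpha)}B(x,\alpha)$ in two scalar variables has norm $O(\kappa^{-1/2})$ if $F$ is smooth and real, and $B$ is bounded in $C^\infty$ and supported in a fixed compact set where $F_{x\alpha}\ne0$.

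For $j\ne k$, let $D_{jk}$ be the set of directions of $x-t$ with $t\in\Omega_j$ and $x\in\Omega_k$. It is a closed arc of length less than $\pi$. Moreover $D_{jk}\cap D_{kl}=\emptyset$. Indeed, suppose that $x_1-t_1=a_1\omega$ and $t_2-x_2=a_2\omega$ with $t_1\in\Omega_j$, $x_1,x_2\in\Omega_k$, $t_2\in\Omega_l$ and $a_1,a_2>0$. Then $a_2x_1+a_1x_2=a_2t_1+a_1t_2$, contrary to \eqref{NE}. We choose slightly larger closed arcs $I_{jk}$ with the same two properties, and smooth cutoffs $\chi_{jk}$ supported in the interior of $I_{jk}$ and equal to $1$ near $D_{jk}$. Define
\[
\cH g(x):=\int e^{i\kappa x\cdot\omega}g(\alpha)\,d\alpha,\qquad
\cY_kg:=\cA_k^{-1}\cB\cH g=\int e^{i\kappa x\cdot\omega}V_k(x,\alpha)g(\alpha)\,d\alpha,
\]
\[
\cG_{jk}z(\alpha):=-\frac{i\kappa}{4\pi}\chi_{jk}(\alpha)\int_{\Gamma_j}e^{-i\kappa t\cdot\omega}z(t)\,dt .
\]

\begin{lemma}\label{L:herg}
For $z\in L^2(\Gamma_j)$ and $k\ne j$ we have $(\cA z)|_{\Gamma_k}=-\cB\cH\cG_{jk}z+O(\kappa^{-\infty})\|z\|$. Moreover $\|\cY_k\|\le C\kappa^{-1/2}$.
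\end{lemma}
\begin{proof}
Let $t\in\Gamma_j$ and let $x$ be near $\Gamma_k$. The cutoff $\chi_{jk}$ is $1$ near the direction of $x-t$ and $0$ near the opposite direction. Sommerfeld's integral for $H_0^{(1)}$ therefore gives $\Phi(x,t)=\frac i{4\pi}\int\chi_{jk}e^{i\kappa(x-t)\cdot\omega}d\alpha+O(\kappa^{-\infty})$ in $C^1$. This proves the first assertion.

Let $U_g$ be the total field when $\cH g$ is scattered by $\Omega_k$ alone, and let $\chi_0\in C_c^\infty(\mathbb R^2)$ be $1$ near $\Omega_k$. The function $U_1:=U_g-(1-\chi_0)\cH g$ is outgoing, vanishes on $\Gamma_k$, and satisfies $(\Delta+\kappa^2)U_1=[\Delta,\chi_0]\cH g$. The right hand side has norm at most $C\kappa^{1/2}\|g\|$ by \cite[Theorem 7.1.26]{H1}. The resolvent estimate for a star-shaped obstacle \cite{CM} and Rellich's identity give the same bound for $\partial_\nu U_1=\kappa\cY_kg$.
\end{proof}

A \emph{word} of length $|w|=n$ is a sequence $w=w_1\cdots w_n$ of indices with $w_r\ne w_{r+1}$. We define the multiple scattering iterates $y_w\in L^2(\Gamma_{w_n})$ by
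\[
y_j:=e^{i\kappa x\cdot\omega(\theta)}V_j(x,\theta),\qquad g_{wk}:=\cG_{w_nk}y_w,\qquad y_{wk}:=\cY_kg_{wk}.
\]
Let $\cT_{jkl}:=\cG_{kl}\cY_k:L^2(I_{jk})\to L^2(I_{kl})$. Let $\cT_w$ be the product of these operators over the consecutive triples of $w$, and the identity if $|w|=2$. Then $g_w=\cT_wg_{w_1w_2}$.

\section{Phases of Reflected Waves}

The aim of this section is to estimate the phases generated by repeated reflection, uniformly in the number of reflections. Estimates of this type go back to \cite{Ik}. They take a simple form when the directions are used as variables.

For $\alpha\in I_{jk}$ and $\beta\in I_{kl}$, let $t\in\Gamma_k$ be the point whose normal has the direction of $\omega(\beta)-\omega(\alpha)$. It is the point at which the direction $\alpha$ is reflected into $\beta$. With $R(t)$ the radius of curvature, put
\[
G_{jkl}(\beta,\alpha):=t\cdot(\omega(\alpha)-\omega(\beta)),\qquad b:=\tfrac14R(t)|\omega(\beta)-\omega(\alpha)|\asymp1 .
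\]
The angle of $\nu(t)$ is $(\alpha+\beta)/2$ plus a constant. Hence $G=G_{jkl}$ satisfies
\begin{equation}\label{G}
\begin{gathered}
G_\alpha=t\cdot\omega'(\alpha),\qquad G_\beta=-t\cdot\omega'(\beta),\\
G_{\alpha\alpha}=-t\cdot\omega(\alpha)-b,\qquad G_{\alpha\beta}=-b,\qquad G_{\beta\beta}=t\cdot\omega(\beta)-b .
\end{gathered}
\end{equation}

\begin{definition}\label{D:front}
A smooth real function $\psi$ on $I_{jk}$ is a \emph{front} if at each $\alpha$
\[
\psi'=-t\cdot\omega',\quad \psi''=t\cdot\omega-\rho\qquad\text{for some } t\in\Omega_j,\ \rho\ge-\ell_0/2 .
\]
It is a \emph{receiver} if at each $\alpha$
\[
\psi'=x\cdot\omega',\quad \psi''=-x\cdot\omega-\tilde\rho\qquad\text{for some } x\in\Omega_k,\ \tilde\rho\ge0 .
\]
\end{definition}

A front describes a family of rays, one in each direction, which leave from the points $t$ and diverge from a focus at distance $\rho$ behind $t$. The functions $x\cdot\omega$ with $x\in\Gamma_k$, and $G_{jkl}(\beta,\cdot)$, are receivers.

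\begin{lemma}\label{L:crit}
The sum $F$ of a front and a receiver has exactly one critical point $\alpha_*$. It lies in $D_{jk}$, and $|F'(\alpha)|\ge c|\alpha-\alpha_*|$ on $I_{jk}$. At $\alpha_*$ we have $x-t=\ell\omega$ with $\ell\ge\ell_0$, and $F''=-(\ell+\rho+\tilde\rho)$.
\end{lemma}
\begin{proof}
We have $F'=|x-t|\sin(\alpha_0-\alpha)$, where $\alpha_0\in D_{jk}$ is the direction of $x-t$. So $F'$ is positive to the left of $D_{jk}$ and negative to the right. Since $|\alpha_0-\alpha|\le|I_{jk}|<\pi$, there is $c>0$ such that $|F'|\le c$ forces $\cos(\alpha_0-\alpha)\ge3/4$. In that case $F''=-(x-t)\cdot\omega-\rho-\tilde\rho\le-\ell_0/4$. The assertions follow.
\end{proof}

The \emph{reflection} of a front $\psi$ on $I_{jk}$ is the critical value of $G_{jkl}(\beta,\cdot)+\psi$, regarded as a function of $\beta\in I_{kl}$. By \eqref{G} it is again a front, and
\begin{equation}\label{mirror}
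\frac{d\alpha_*}{d\beta}=-\frac b{\ell+\rho+b},\qquad \rho_{\rm new}=\frac{b(\ell+\rho)}{\ell+\rho+b}>0 .
\end{equation}

Let $|w|=n\ge3$, $\alpha_1=\alpha\in I_{w_1w_2}$ and $\alpha_{n-1}=\beta\in I_{w_{n-1}w_n}$. By reflecting the front $G_{w_1w_2w_3}(\cdot,\alpha)$ repeatedly, we see that
\begin{equation}\label{action}
\sum_{r=2}^{n-1}G_{w_{r-1}w_rw_{r+1}}(\alpha_r,\alpha_{r-1})
\end{equation}
has exactly one critical point in the variables $\alpha_r\in I_{w_rw_{r+1}}$, $2\le r\le n-2$. This point is a billiard path with reflection points $t_r\in\Gamma_{w_r}$, $2\le r\le n-1$. We denote the critical value by $G_w(\beta,\alpha)$, and put
\[
\Lambda_w:=|\partial_\alpha\partial_\beta G_w|,\qquad \mu_w:=\min\{1,\max\Lambda_w\}.
\]
For $n\le2$ we put $\mu_w:=1$.

\begin{lemma}\label{L:chain}
{\rm(i)} The functions $\alpha_r(\beta,\alpha)$, $\nabla G_w$ and $\nabla\log\Lambda_w$ are bounded in $C^\infty$, and $\Lambda_w\asymp\mu_w$. The function $G_w(\cdot,\alpha)$ is a front with $\rho\ge0$, and $G_w(\beta,\cdot)$ is a receiver.

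{\rm(ii)} Adding a letter at either end of $w$ does not increase $\mu_w$. We have $\mu_{uv}\asymp\mu_u\mu_v$ whenever $uv$ is a word, and $c^{|w|}\le\mu_w\le Cq^{|w|}$ for some $q<1$.
\end{lemma}
\begin{proof}
Let $\ell_r:=|t_{r+1}-t_r|$ and let $b_r$ be the value of $b$ at $t_r$. By \eqref{G}, the Hessian of \eqref{action} in all $n-1$ variables is
\[
-t_2\cdot\omega(\alpha)\,d\alpha^2+t_{n-1}\cdot\omega(\beta)\,d\beta^2-Q,\qquad
Q:=\sum_{r=2}^{n-2}\ell_r\,d\alpha_r^2+\sum_{r=2}^{n-1}b_r(d\alpha_{r-1}+d\alpha_r)^2 .
\]
Since $Q\ge0$, the assertions on fronts and receivers hold.

Let $H$ be the matrix of $Q$ in the interior variables. It is tridiagonal and diagonally dominant, so $\|H^{-1}\|_{\ell^\infty\to\ell^\infty}\le1/\ell_0$. Each critical point equation involves three consecutive variables and comes from a finite list. Repeated implicit differentiation thus shows that the $\alpha_r$, and by \eqref{G} also $\nabla G_w$, are bounded in $C^\infty$. A first derivative satisfies
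\[
(\ell_r+b_r+b_{r+1})\dot\alpha_r=-b_r\dot\alpha_{r-1}-b_{r+1}\dot\alpha_{r+1}.
\]
Hence $|\dot\alpha_r|\le q\max\{|\dot\alpha_{r-1}|,|\dot\alpha_{r+1}|\}$ with a fixed $q<1$, and $|\dot\alpha_r|\le Cq^{\min\{r,n-r\}}$. By interpolation, $|\partial^p\alpha_r|\le C_pq^{\min\{r,n-r\}/2}$ for $p\ge1$, and these bounds have a bounded sum over $r$. Cramer's rule gives $\Lambda_w=b_2\cdots b_{n-1}/\det H$. Therefore
\[
\partial\log\Lambda_w=\sum_r\partial\log b_r-\operatorname{tr}(H^{-1}\partial H)
\]
is bounded in $C^\infty$, and $\Lambda_w\asymp\max\Lambda_w$.

Suppose that $w$ is covered by a prefix $u$ and a suffix $v$ that overlap in two letters, with $|u|,|v|\ge3$. Then $G_w$ is the critical value of $G_v+G_u$, so
\[
\Lambda_w=\frac{\Lambda_u\Lambda_v}{\ell+\rho+\tilde\rho}\asymp\Lambda_u\Lambda_v .
\]
If $|v|=3$, then $\Lambda_v=\tilde\rho=b$, and so $c\le\Lambda_w/\Lambda_u\le q$. The case $|u|=3$ is symmetric. This gives $\Lambda_w\asymp\mu_w$ and (ii).
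\end{proof}

We say that $\psi$ is \emph{attached to} $w$ if $\psi'(\beta)=(\partial_\beta G_w)(\beta,\sigma(\beta))$ with $\sigma$ bounded in $C^\infty$. The next lemma shows that the distance between two such phases is determined by their common recent history.

\begin{lemma}\label{L:sep}
Let $\psi,\tilde\psi$ be attached to words $w,\tilde w$ whose longest common suffix $v$ has at least three letters. Then $|\partial^p(\psi-\tilde\psi)|\le C_p\mu_v$ for $p\ge1$. If $|w|,|\tilde w|\ge|v|+2$, then also $|\psi'-\tilde\psi'|\ge c\mu_v$.
\end{lemma}
\begin{proof}
Let $\alpha(\beta)$ and $\tilde\alpha(\beta)$ be the directions in the two paths that correspond to the pair $v_1v_2$. They are bounded in $C^\infty$, and
\[
\psi'(\beta)-\tilde\psi'(\beta)=\int_{\tilde\alpha(\beta)}^{\alpha(\beta)}\partial_\alpha\partial_\beta G_v\,d\alpha .
\]
Lemma \ref{L:chain} gives the upper bounds. For the lower bound it suffices to show that $|\alpha-\tilde\alpha|\ge c$.

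Let $j\ne k$ be the letters that precede $v$ in the two words. Consider the oriented lines obtained by reflecting at $\Omega_{v_1}$ a ray from $\Omega_j$, and those obtained from a ray from $\Omega_k$. These two sets are compact. They are disjoint, because the reflected line determines the incoming line, which cannot meet three obstacles. So they are a positive distance apart. The lines on which our two paths leave $\Omega_{v_1}$ belong one to each set. They are the values at $\alpha$ and at $\tilde\alpha$ of the uniformly Lipschitz map $\alpha\mapsto(\alpha,\partial_\alpha G_v(\beta,\alpha))$. Hence $|\alpha-\tilde\alpha|\ge c$.
\end{proof}

We now relate $\mu_w$ to $\delta$. By \eqref{G}, $G_w$ is the generating function of the iterated billiard map in the coordinates $(\alpha,\xi)$. Since its second derivatives are bounded, the differential of this map has norm $\asymp1/\mu_w$. Thus
\[
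\Pi(d):=\lim_{n\to\infty}\frac1n\log\sum_{|w|=n}\mu_w^d
\]
is the topological pressure associated with the unstable Jacobian on the trapped set, which is coded by the bi-infinite words. Bowen's formula states that the dimension of this set is $2\delta$, where $\delta$ is the zero of $\Pi$, and it is known that $\Pi(1)<0$; see \cite{BR} and \cite[Sections 1 and 2.1]{V1}. So $\delta<1$. As $\Pi(0)=\log(J-1)$, we have $\delta=0$ exactly when $J=2$.

For $X\ge1$ let $T(X):=\{w:\mu_w\ge1/X\}$. Let $\partial T(X)$, respectively $\partial'T(X)$, consist of the words outside $T(X)$ that enter $T(X)$ when their last, respectively first, letter is deleted. These words have $|w|\ge3$ and $\mu_w\asymp1/X$. We fix $C_1$ so that they all lie in $T(C_1X)$.

\begin{lemma}\label{L:count}
We have $\#\partial T(X)\asymp X^\delta$, and there are $O(X^\delta)$ words with $\mu_w\asymp1/X$. Consequently $\#T(X)\le CX^\delta$ if $J\ge3$, and $\#T(X)\le C\log(2X)$ if $J=2$.
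\end{lemma}
\begin{proof}
Let $\Sigma_n:=\sum_{|w|=n}\mu_w^\delta$. Any two words can be joined by inserting at most one letter, so $\Sigma_{n+n'}\asymp\Sigma_n\Sigma_{n'}$. Since $\Pi(\delta)=0$, Fekete's lemma applied to $C\Sigma_n$ and to $c\Sigma_n$ gives $\Sigma_n\asymp1$. The same holds if the first letter is prescribed. Hence the sum of $\mu^\delta$ over the extensions of $w$ of a given length is $\asymp\mu_w^\delta$. Every sufficiently long word has exactly one prefix in $\partial T(X)$, so $\sum_{w\in\partial T(X)}\mu_w^\delta\asymp1$. This is the first assertion. A word with $\mu_w\asymp1/X$ is obtained from a word of $\partial T(CX)$ by deleting boundedly many final letters, which gives the second. The last follows by dyadic summation.
\end{proof}

\section{Iterated Integral Operators}

In this section we show that the kernel of $\cT_w$ has a single phase and a non-oscillatory amplitude, even when the length of $w$ is of order $\log\kappa$.

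The kernel of $\cT_{jkl}$ is $-\frac{i\kappa}{4\pi}\chi_{kl}(\beta)\int_{\Gamma_k}e^{i\kappa t\cdot(\omega(\alpha)-\omega(\beta))}V_k(t,\alpha)\,dt$. The phase has two nondegenerate critical points, both with $|\omega(\alpha)\cdot\nu|\ge c$. One is the reflection point, and the other lies in the shadow. Away from them each integration by parts gains $\kappa^{-2/3}$. By Proposition \ref{P:MT} and stationary phase, the kernel is
\begin{equation}\label{Majda}
(\kappa/2\pi)^{1/2}e^{i\kappa G_{jkl}}\chi_{kl}(\beta)\big(-e^{i\pi/4}b^{1/2}+O(\kappa^{-1})\big),
\end{equation}
where the remainder estimate holds with all derivatives. This is Majda's formula \cite{Ma}. By H\"ormander's theorem, $\|\cT_{jkl}\|\le C$.

\begin{lemma}\label{L:kernel}
Fix $C_0$ and let $3\le|w|=n\le C_0\log\kappa$. The kernel of $\cT_w$ is $(\kappa/2\pi)^{1/2}e^{i\kappa G_w}K_w$, where, with all derivatives in $(\beta,\alpha)$,
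\[
K_w=(-1)^ne^{i\pi/4}\chi_{w_{n-1}w_n}(\beta)\Lambda_w^{1/2}+O(h\mu_w^{1/2}).
\]
\end{lemma}
\begin{proof}
Write $G_r,\Lambda_r,\mu_r,K_r$ for the quantities that belong to the prefix of length $r$, and $\chi_r:=\chi_{w_{r-1}w_r}$. For $4\le r\le n$ and for amplitudes $a(\cdot,\alpha)$ supported in $\supp\chi_{r-1}$, put
\[
\cU_ra:=e^{-i\kappa G_r}\,\cT_{w_{r-2}w_{r-1}w_r}\big(e^{i\kappa G_{r-1}}a\big).
\]
Then $K_w=\cU_n\cdots\cU_4K_3$. By \eqref{Majda}, Lemmas \ref{L:crit} and \ref{L:chain}, and stationary phase, $\cU_r=\cU_r^0+\kappa^{-1}\mathcal E_r$, where
\[
\cU_r^0a(\beta,\alpha)=-\chi_r(\beta)\Big(\frac{\Lambda_r(\beta,\alpha)}{\Lambda_{r-1}(\alpha_{r-2},\alpha)}\Big)^{1/2}a(\alpha_{r-2},\alpha)
\]
and $\|\mathcal E_ra\|_{C^p}\le C_p\|a\|_{C^{p'}}$ for some $p'=p'(p)$. In a product of the $\cU_r^0$ the quotients telescope and the inner cutoffs equal $1$. So Lemma \ref{L:chain} gives
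\begin{equation}\label{U0}
\|\cU^0_{r'}\cdots\cU^0_{r+1}a\|_{C^p}\le C_p(\mu_{r'}/\mu_r)^{1/2}\|a\|_{C^p}.
\end{equation}

Fix $p$. Call $\eta\ge0$ admissible if there are $C$ and $p'$ such that, for all $\kappa$, $w$, $r$ and $a$ under consideration,
\[
\|\cU_n\cdots\cU_{r+1}a\|_{C^p}\le C\kappa^\eta(\mu_n/\mu_r)^{1/2}\|a\|_{C^{p'}} .
\]
Some $\eta$ is admissible. Indeed, the inner conjugations cancel, so the left hand side is at most $C_p\kappa^{p+1}C^n\|a\|_{C^p}$, while $\mu_n/\mu_r\ge c^n$ and $n\le C_0\log\kappa$. Now consider the identity
\[
\cU_n\cdots\cU_{r+1}-\cU^0_n\cdots\cU^0_{r+1}
=\kappa^{-1}\sum_{r'=r+1}^n\cU_n\cdots\cU_{r'+1}\,\mathcal E_{r'}\,\cU^0_{r'-1}\cdots\cU^0_{r+1}.
\]
The sum has at most $C\kappa^{1/2}$ terms. With \eqref{U0}, this shows that $\max\{\eta-1/2,0\}$ is admissible whenever $\eta$ is. Hence $0$ is admissible. One more use of the identity, with $r=3$, proves the lemma.
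\end{proof}

From now on all words to which we apply this lemma satisfy $\mu_w\ge c/\kappa$, and hence $|w|\le C_0\log\kappa$.

In a penumbra the amplitudes vary on the scale $h$, so we need a version of stationary phase for this borderline case. Let $F(x,\alpha)$ be as in Lemma \ref{L:crit} for each value of a parameter $x$, with $\nabla F$ bounded in $C^\infty$ and with critical point $\alpha(x)$. For $B(x,\cdot)$ supported in $\supp\chi_{jk}$, define $\tilde B$ and $B^\sharp$ by
\[
(\kappa/2\pi)^{1/2}\int e^{i\kappa F}B\,d\alpha=e^{i\kappa F(x,\alpha(x))}\tilde B(x),\qquad B^\sharp(x,z):=B(x,\alpha(x)+hz).
\]

\begin{lemma}\label{L:SP}
Fix $x$, and let $M\ge1$ and $\eta>0$.

{\rm(i)} If $|\partial_x^p\partial_z^{p'}B^\sharp|\le C_{pp'}M^p(1+|z|)^{p+2}$ for all $p,p',z$, then $|\partial^p\tilde B(x)|\le C_pM^p$.

{\rm(ii)} If $|B^\sharp|\le C$ and $|\partial_z^pB^\sharp|\le C_p\eta(1+|z|)$ for $p\ge1$, then
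\[
\tilde B(x)=e^{-i\pi/4}|F_{\alpha\alpha}(x,\alpha(x))|^{-1/2}B(x,\alpha(x))+O(\eta+h).
\]
\end{lemma}
\begin{proof}
We have $\tilde B=(2\pi)^{-1/2}\int e^{iz^2Q(x,hz)}B^\sharp\,dz$ with $Q$ bounded in $C^\infty$. Differentiating the exponential in $x$ produces factors of polynomial growth in $z$. The $z$-derivative of the phase has modulus at least $c|z|$, and its higher $z$-derivatives are bounded. So each integration by parts in $|z|\ge1$ gains a factor $|z|^{-1}$, which proves (i). For (ii), apply the same argument to $B(x,\alpha)-B(x,\alpha(x))\chi_{jk}(\alpha)$, and ordinary stationary phase to the subtracted term.
\end{proof}

The hypotheses will always be checked by means of the inequality
\begin{equation}\label{temp}
\varrho(\alpha+hz)^{-1}\le C(1+|z|)\varrho(\alpha)^{-1},
\end{equation}
which holds for every uniformly Lipschitz weight $\varrho\ge h$.

\section{Oscillation of the Multiple Scattering Iterates}

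In this section we prove that each iterate $y_w$ is a sum of at most three oscillatory terms. Two are reflected by the first obstacle, and the third forms its shadow.

We begin with the first interaction. On $I_{jk}$ choose the branch of $s:=\alpha-\theta$ with $|s|\le3\pi/2$. Fix $\zeta\in C_c^\infty(-1,1)$, equal to $1$ near $0$, and put $g_{jk}^0:=\zeta(s/h)g_{jk}$. We take the support of $\zeta$ so small that $g_{jk}^0=0$ unless $\theta\in I_{jk}$. When $\theta\notin I_{jk}$, all terms with superscript $0$ are omitted.

\begin{lemma}\label{L:refl}
There are fronts $\psi^\pm$ on $I_{jk}$, independent of $\kappa$ and bounded in $C^\infty$, such that $g_{jk}=g_{jk}^0+g_{jk}^++g_{jk}^-$, where $g_{jk}^\pm=(\kappa/2\pi)^{1/2}e^{i\kappa\psi^\pm}a^\pm$ and
\[
|\partial^pa^\pm|\le C_p(h+|s|)^{-p},\qquad
a^\pm=-e^{i\pi/4}\chi_{jk}b^{1/2}1_{\{\pm s>0\}}+O\Big(\frac{\kappa^{-1/3}}{h+|s|}\Big).
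\]
For $\pm s>0$, the ray of $\psi^\pm$ is the incident ray reflected by $\Omega_j$ into the direction $\alpha$, and $b$ refers to this reflection.
\end{lemma}
\begin{proof}
We have $\omega(\theta)-\omega(\alpha)=-2\sin(s/2)\mathbf n$ with $\mathbf n:=\omega'(\theta+s/2)$. The function $t\cdot\mathbf n$ on $\Gamma_j$ has two nondegenerate critical points $t_\pm$, at which $\nu=\pm\mathbf n$. Put $\psi^\pm:=t_\pm\cdot(\omega(\theta)-\omega(\alpha))$. We split the integral that defines $g_{jk}$ into two parts, each vanishing near one critical point, and use a Morse coordinate $z$ centered at the other. This gives the decomposition, with
\[
a^\pm=(1-\zeta(s/h))\chi_{jk}\,\kappa^{1/2}\int e^{\pm i\lambda z^2}B(z,s)\,dz,\qquad\lambda:=2\kappa\sin(s/2).
\]
Here $B$ is $V_j(t,\theta)$ times a smooth compactly supported function independent of $\kappa$.

Let $s_0>0$ be small. For $|s|\ge s_0$ the argument for \eqref{Majda} gives both estimates. It also shows that $a^\pm=O(\kappa^{-\infty})$, with all derivatives, when $\pm s\le-s_0$.

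Let now $ch\le|s|\le s_0$. By \eqref{MT}, $|\partial^pB|\le C_p\varrho^{1-p}$ with $\varrho:=\kappa^{-1/3}+|z-z_0|$, where $z_0$ is the shadow boundary and $|z_0|\asymp|s|$. Put $\tau:=|\lambda|^{1/2}z$ and $\varrho_0:=|s|+|\lambda|^{-1/2}$. Then
\[
\varrho\le C\varrho_0(1+|\tau|),\qquad |s|/\varrho\le C(1+|\tau|),\qquad\text{and}\quad |\lambda|^{-1/2}/\varrho\le C\ \text{ if }|\tau|\ge1 .
\]
Indeed, if $|s|\le\kappa^{-1/3}$, then $\varrho\asymp\kappa^{-1/3}+|z|$ and $|\lambda|^{-1/2}\ge c\kappa^{-1/3}$. If $|s|\ge\kappa^{-1/3}$, then $|\lambda|^{-1/2}\le C\kappa^{-1/3}$, and either $\varrho\ge c|s|$ or $|\tau|\ge c(\kappa|s|^3)^{1/2}\ge c\kappa^{1/3}|s|$.

Applying $(s\partial_s)^p$ under the integral sign therefore produces an amplitude bounded by $C_p\varrho_0(1+|\tau|)^{2p+1}$. All its $\tau$-derivatives obey such a bound in $|\tau|\ge1$. Integration by parts in that region gives
\[
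|(s\partial_s)^pa^\pm|\le C_p\kappa^{1/2}|\lambda|^{-1/2}\varrho_0\le C_p(|s|^{1/2}+h/|s|)\le C_p ,
\]
which is the first estimate. The second follows from it when $|s|\le\kappa^{-1/3}$. Otherwise all $\tau$-derivatives of $B$ of positive order are $O(|\lambda|^{-1/2})$, so the integral equals $B(0,s)\int e^{\pm i\lambda z^2}dz+O(|\lambda|^{-1})$. We insert the second formula of \eqref{MT}, noting that $\omega(\theta)\cdot\nu(t_\pm)=\mp\sin(s/2)$. The total error is $O(h/|s|+\kappa^{-1/3}|s|^{-1/2})$, as required.

Finally, $\psi^\pm$ satisfies the equations of Definition \ref{D:front} with $t=t_\pm$ and $\rho=\dot t_\pm\cdot\omega'=\pm\frac12R(t_\pm)\sin(s/2)$. We slow the point $t_\pm(\alpha)$ down so that it is at rest for $\pm s\le-2s_0$ and unchanged for $\pm s\ge-s_0$, and redefine $\psi^\pm$ by integrating $-t_\pm\cdot\omega'$. Then $\rho\ge-Cs_0\ge-\ell_0/2$. The phase changes only where $a^\pm=O(\kappa^{-\infty})$, so the change can be absorbed in $a^\pm$.
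\end{proof}

We next treat the shadow part.

\begin{lemma}\label{L:shadow}
Let $G(x,\alpha)$ be real, with $\nabla G$ bounded in $C^\infty$. Suppose that $|\partial_x^p\partial_\alpha^{p'}K(x,\alpha)|\le C_{pp'}M(x)^ph^{-p'}$ for $|s|\le h$, where $M\ge1$. Then
\[
\int e^{i\kappa G}Kg_{jk}^0\,d\alpha=e^{i\kappa G(x,\theta)}E\big(x,G_\alpha(x,\theta)\big),
\]
where, with $P:=P_j(\theta)$ and $\varrho:=h+\dist(\xi,\partial P)$,
\[
|\partial_x^p\partial_\xi^{p'}E(x,\xi)|\le C_{pp'}M(x)^p\varrho^{-p'},\qquad
E(x,\xi)=-\chi_{jk}(\theta)K(x,\theta)1_P(\xi)+O(\kappa^{-1/3}/\varrho).
\]
\end{lemma}
\begin{proof}
Put $s=hz$ and $t^\perp:=t\cdot\omega'(\theta)$. By Taylor's formula,
\[
\kappa\big[G(x,\alpha)-G(x,\theta)+t\cdot(\omega(\theta)-\omega(\alpha))\big]=z\,\frac{G_\alpha(x,\theta)-t^\perp}h+z^2Q(x,t,hz),
\]
with $Q$ bounded in $C^\infty$. So the formula holds with
\[
E(x,\xi):=-\frac i{4\pi h}\int_{\Gamma_j}\hat K\Big(x,t,\frac{\xi-t^\perp}h\Big)V_j(t,\theta)\,dt,
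\]
\[
\hat K(x,t,\tau):=\int e^{iz\tau+iz^2Q}\zeta(z)(\chi_{jk}K)(x,\theta+hz)\,dz .
\]
The function $\hat K$ and its derivatives decrease rapidly in $\tau$, each $x$-derivative costing a factor $M$. Moreover $\int\hat K\,d\tau=2\pi\chi_{jk}(\theta)K(x,\theta)$.

On the lit half and on the shadowed half of $\Gamma_j$ we use $t^\perp\in P$ as the variable. Let $r:=\dist(t^\perp,\partial P)$, so that $|\omega(\theta)\cdot\nu|\asymp r^{1/2}$. Then $V_j\,dt=\tilde V\,dt^\perp$, and \eqref{MT} gives
\[
|\partial^p\tilde V|\le C_p(1+\kappa^{-1/3}r^{-1/2})r^{-p},\qquad \tilde V=-2i\,1_{\rm lit}+O(\kappa^{-1/3}r^{-1/2}).
\]
Also $|\partial^pt|\le C_pr^{-p}$. As $\kappa^{-1/3}h^{-1/2}\le1$, the mean of $|\tilde V|$ over any interval of length $h$ is bounded. This gives the derivative bounds with $h$ in place of $\varrho$, and proves the lemma when $\varrho\le4h$.

If $\varrho>4h$, the part of the integral with $|\xi-t^\perp|\ge\varrho/4$ gains any power of $h/\varrho$. In the part with $|\xi-t^\perp|\le\varrho/2$ we have $r\ge\varrho/4$, and we substitute $t^\perp=\xi-h\tau$. The $\xi$-derivatives then fall on $\tilde V$, on $t$ and on the cutoff that separates the two parts, and each costs $C/\varrho$. Freezing $\tilde V$ and $t$ at $t^\perp=\xi$ causes an error $O(h/\varrho)$ and yields the stated leading term.
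\end{proof}

For $|w|=n\ge2$ and $\epsilon\in\{+,-,0\}$ put $g_w^\epsilon:=\cT_wg^\epsilon_{w_1w_2}$. Let $\psi_w^\pm$ be the front obtained by reflecting $\psi^\pm$ along $w$, and let $\sigma_w^\pm(\beta)\in I_{w_1w_2}$ be the first direction of its ray with final direction $\beta$. For $n\ge3$ let $\psi_w^0:=G_w(\cdot,\theta)$.

We call a ray of $\psi_w^\pm$ \emph{active} if $\pm(\sigma_w^\pm-\theta)>0$. It then comes from a line of direction $\theta$ reflected by $\Omega_{w_1}$. We call a ray of $\psi_w^0$ \emph{active} if its first line, which has direction $\theta$, crosses $\Omega_{w_1}$. In both cases $\xi$ denotes the impact parameter of this line of direction $\theta$.

\begin{lemma}\label{L:dens}
Let $n\ge3$, or let $n=2$ and $\epsilon=\pm$. Then $g_w^\epsilon=(\kappa/2\pi)^{1/2}e^{i\kappa\psi_w^\epsilon}a_w^\epsilon$, and $\psi_w^\epsilon$ is attached to $w$ if $n\ge3$. There is a set $S_w^\epsilon$ of one or two directions, independent of $\kappa$, such that
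\[
|\partial^pa_w^\epsilon|\le C_p\mu_w^{1/2}\varrho^{-p},\qquad |a_w^\epsilon-\bar a_w^\epsilon|\le C\kappa^{-1/3}\mu_w^{-1/2}\varrho^{-1},
\]
where $\varrho:=\min\{1,\,h/\mu_w+\dist(\beta,S_w^\epsilon)\}$. Here $\bar a_w^\epsilon:=(-1)^{n-1}e^{i\pi/4}\chi_{w_{n-1}w_n}|d\xi/d\beta|^{1/2}$ on active rays, and $\bar a_w^\epsilon:=0$ otherwise.
\end{lemma}
\begin{proof}
For $n=2$ this is Lemma \ref{L:refl}, since $|d\xi/d\alpha|=b$. Let $n\ge3$ and $\epsilon=\pm$. Then $\sigma=\sigma_w^\pm(\beta)$ is the critical point of $F=G_w(\beta,\cdot)+\psi^\pm$, and $|\sigma'|=\Lambda_w/|F_{\alpha\alpha}|$. So $\sigma$ is monotone, $|\sigma'|\asymp\mu_w$, and $|\partial^p\sigma|\le C_p\mu_w$ for $p\ge1$. We apply Lemma \ref{L:SP} to $B=\mu_w^{-1/2}K_wa^\pm$. By \eqref{temp} and Lemmas \ref{L:kernel} and \ref{L:refl}, we may take
\[
M=1+\frac{\mu_w}{h+|\sigma-\theta|},\qquad \eta=\frac h{h+|\sigma-\theta|}.
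\]
Let $S_w^\pm$ consist of the point at which $|\sigma-\theta|$ is least. Then $h+|\sigma-\theta|\ge c\mu_w\varrho$, and both estimates follow.

For $\epsilon=0$ we apply Lemma \ref{L:shadow} with $G=G_w$, $K=\mu_w^{-1/2}K_w$ and $M=1$. The function $\xi(\beta)=\partial_\alpha G_w(\beta,\theta)$ has the three properties just listed for $\sigma$. We let $S_w^0$ consist of the points at which $\xi$ is closest to each endpoint of $P_{w_1}(\theta)$, and conclude by the chain rule. If some ray is active, then $\theta\in D_{w_1w_2}$, and so $\chi_{w_1w_2}(\theta)=1$.
\end{proof}

It remains to pass from the directions to the boundary. For a finite nonempty set $Z\subset\Gamma_k$, we call $W$ a \emph{graded amplitude} with respect to $Z$ if
\begin{equation}\label{graded}
|\partial^pW(x)|\le C_p\dist(x,Z)^{-p},\qquad x\in\Gamma_k\setminus Z,\quad p\ge0 .
\end{equation}

\begin{lemma}\label{L:bdry}
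Let $\psi$ be a front on $I_{jk}$ with $\psi'$ bounded in $C^\infty$, and let $S$ be a set of one or two directions. For $x\in\Gamma_k$ let $\alpha(x)$ and $\phi(x)$ be the critical point and the critical value of $F=x\cdot\omega+\psi$. Let $Z$ be the set where $\omega(\alpha(x))\cdot\nu(x)=0$ or $\alpha(x)\in S$. Then $1\le\#Z\le C$ and $\dist(\alpha(x),S)\ge c\dist(x,Z)^2$.

If $a$ is supported in $\supp\chi_{jk}$ and $|\partial^pa|\le C_p(h+\dist(\cdot,S))^{-p}$, then
\[
\cY_k\big((\kappa/2\pi)^{1/2}e^{i\kappa\psi}a\big)=e^{i\kappa\phi}W,
\]
where $W$ satisfies \eqref{graded} and, with all quantities evaluated at $\alpha(x)$,
\[
W=2ie^{-i\pi/4}|F_{\alpha\alpha}|^{-1/2}\min\{\omega\cdot\nu,0\}\,a+O\big(\kappa^{-1/3}\dist(x,Z)^{-2}\big).
\]
\end{lemma}
\begin{proof}
Let $e(x):=\omega(\alpha(x))\cdot\nu(x)$, and let $Z_0$ be its zero set. Implicit differentiation gives $|\alpha'|=|e|/|F_{\alpha\alpha}|$, so $Z_0\ne\emptyset$. Where $|e|$ is small, $e'=\alpha'\,\omega'\cdot\nu+\omega\cdot\nu'$ has modulus close to the curvature. Hence $\#Z_0\le C$ and $|\alpha'|\asymp|e|\asymp\dist(x,Z_0)$. Since $\alpha$ is strictly monotone between the points of $Z_0$, also $\#Z\le C$.

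Let $r:=\dist(x,Z)$. On the arc of radius $r/2$ about $x$, the function $\alpha$ is monotone and avoids $S$. Therefore $\dist(\alpha(x),S)\ge cr\dist(x,Z_0)\ge cr^2$, and consequently
\begin{equation}\label{chain}
|\partial^p\alpha(x)|\le C_p\dist(\alpha(x),S)\,r^{-p},\qquad p\ge1 .
\end{equation}
By \eqref{chain}, \eqref{MT}, \eqref{temp} and the chain rule, $B=V_ka$ satisfies the hypotheses of Lemma \ref{L:SP} with $M=C/r$ and $\eta=h/r^2$. That lemma and the second formula of \eqref{MT} complete the proof.
\end{proof}

We can now describe all the iterates.

\begin{theorem}\label{T:iter}
For each word $w$ there are at most three smooth real phases $\phi_w^\epsilon$ on $\Gamma_{w_n}$, sets $Z_w^\epsilon$ with $1\le\#Z_w^\epsilon\le C$, and functions $\bar W_w^\epsilon$, all independent of $\kappa$, with the following property. If $\mu_w\ge c/\kappa$, then
\[
y_w=\sum_\epsilon e^{i\kappa\phi_w^\epsilon}W_w^\epsilon,\qquad \|W_w^\epsilon-\bar W_w^\epsilon\|\le C\kappa^{-1/12},
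\]
and both $W_w^\epsilon$ and $\bar W_w^\epsilon$ are graded amplitudes with respect to $Z_w^\epsilon$. If the ray through $x$ is active and its direction satisfies $\omega\cdot\nu(x)<0$, then $\bar W_w^\epsilon$ is the amplitude of geometrical optics,
\begin{equation}\label{GO}
\bar W_w^\epsilon(x)=2i(-1)^n|\omega\cdot\nu|^{1/2}|d\xi/dx|^{1/2}.
\end{equation}
Otherwise $\bar W_w^\epsilon(x)=0$.
\end{theorem}
\begin{proof}
For $n=1$ there is a single term, with phase $x\cdot\omega(\theta)$ and with all rays active, and the theorem follows from \eqref{MT}.

In the cases covered by Lemma \ref{L:dens} we apply Lemma \ref{L:bdry} to $\mu_w^{-1/2}a_w^\epsilon$. With $r:=\dist(x,Z_w^\epsilon)$ this gives \eqref{graded} and
\[
|W_w^\epsilon-\bar W_w^\epsilon|\le C\min\{\mu_w^{1/2},\,\kappa^{-1/3}\mu_w^{-1/2}r^{-2}\}.
\]
The integral of the square of this bound is at most $C\kappa^{-1/6}$.

For $n=2$ and $\epsilon=0$ the phase is $x\cdot\omega(\theta)$, and the active rays are the incident lines that cross $\Omega_{w_1}$. Let $Z_0$ be the zero set of $\omega(\theta)\cdot\nu$ on $\Gamma_{w_2}$. We apply Lemma \ref{L:shadow} with $G=x\cdot\omega$, $K=V_{w_2}$ and $M=C/\dist(x,Z_0)$. The function $\xi(x)=x\cdot\omega'(\theta)$ satisfies $|\xi'|\asymp\dist(x,Z_0)$. So \eqref{chain} holds with $\xi$ and $\partial P$ in place of $\alpha$ and $S$, and the same conclusions follow for $Z_w^0:=Z_0\cup\xi^{-1}(\partial P)$.

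In all cases $\bar W_w^\epsilon$ inherits \eqref{graded} as $\kappa\to\infty$.
\end{proof}

\section{Oscillation of the Solution}

In this section we sum the iterates. The triangle inequality is too weak for this, since $\sum_w\mu_w^{1/2}$ diverges when $\delta\ge1/2$, and for $0<\delta<1/2$ it gives the wrong exponent. We use instead the almost orthogonality of the reflected waves.

\begin{lemma}\label{L:orth}
Let $1\le X\le\kappa$, let $\cW$ be a set of words with $|w|\ge3$ and $\mu_w\asymp1/X$, and let the functions $\eta_w^\epsilon$ be bounded in $C^\infty$. Then
\[
\Big\|\sum_{w\in\cW}\sum_\epsilon\eta_w^\epsilon g_w^\epsilon\Big\|\le C\kappa^{1/2}X^{(\delta-1)/2}.
\]
\end{lemma}
\begin{proof}
We may fix $\epsilon$ and the last three letters of $w$. If $v$ is the longest common suffix of $w,\tilde w\in\cW$, we claim that
\begin{equation}\label{cross}
\big|(\eta_w^\epsilon g_w^\epsilon,\eta_{\tilde w}^\epsilon g_{\tilde w}^\epsilon)\big|\le C\kappa X^{-1}(X\mu_v)^{-2}.
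\end{equation}
If one of the words has at most $|v|+1$ letters, then $X\mu_v\asymp1$, and \eqref{cross} follows from $|a_w^\epsilon|\le C\mu_w^{1/2}$. Otherwise we integrate by parts twice. By Lemma \ref{L:dens}, a derivative of an amplitude costs at most $C(1+\kappa^{1/2}/X)$. By Lemma \ref{L:sep}, each integration then gains a factor
\[
C\,\frac{1+\kappa^{1/2}/X}{\kappa\mu_v}\le\frac C{X\mu_v}.
\]
This proves \eqref{cross}.

Fix $w$ and a suffix $v$ of $w$. If $\tilde w=uv\in\cW$, then $\mu_u\asymp1/(X\mu_v)$, so there are at most $C(X\mu_v)^\delta$ such words. Since $X\mu_v\ge cq^{|v|-|w|}$, the sum of \eqref{cross} over $\tilde w$ is at most $C\kappa/X$. There are at most $CX^\delta$ choices of $w$, and the lemma follows.
\end{proof}

A \emph{structured sum of level $X$} is a function
\[
\sum_{w\in T(C_1X)}\sum_\epsilon e^{i\kappa\phi_w^\epsilon}\tilde W_w^\epsilon
\]
in which each $\tilde W_w^\epsilon$ is a graded amplitude with respect to $Z_w^\epsilon$, with constants $C_p$ independent also of $X$. The main result of this section is the following.

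\begin{theorem}\label{T:structure}
Let $y$ be the solution of \eqref{eq}, and let $1\le X\le\kappa$.

{\rm(i)} There is a structured sum $z_X$ of level $X$ with $\|f-\cA z_X\|\le CX^{(\delta-1)/2}$.

{\rm(ii)} We have $\big\|y-\sum_{w\in T(X)}y_w\big\|\le CX^{(\delta-1)/2}+C\kappa^{(\delta-1)/2}\log\kappa$. In particular $\|y\|\le C$.

{\rm(iii)} There is a structured sum $z$ of level $\kappa$ with $\|y-\kappa z\|=O(\kappa^{-\infty})$.
\end{theorem}
\begin{proof}
All sums below have $O(\kappa)$ terms, so errors $O(\kappa^{-\infty})$ may be added up.

(i) By Lemma \ref{L:herg}, for $g\in L^2(I_{jk})$,
\begin{equation}\label{tele}
\cA\cY_kg=(\cB\cH g)|_{\Gamma_k}-\sum_{l\ne k}(\cB\cH\cT_{jkl}g)|_{\Gamma_l}+O(\kappa^{-\infty})\|g\| .
\end{equation}
The analogous formula holds for the one-letter iterates. Summing over $T(X)$, we obtain
\[
f-\cA\sum_{w\in T(X)}y_w=\sum_{w\in\partial T(X)}(\cB\cH g_w)|_{\Gamma_{w_n}}+O(\kappa^{-\infty}).
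\]
The trace of a wave can concentrate near grazing, so we first remove the grazing rays from this residual.

The reflection point $t$ in \eqref{G} satisfies $|\omega(\alpha)\cdot\nu(t)|\ge c$. Hence $t\cdot\omega'(\alpha)$ stays at distance at least $3c_1$ from $\xi_k^\pm(\alpha)$, for a fixed $c_1>0$. Take $\zeta_1\in C_c^\infty(-2c_1,2c_1)$ equal to $1$ on $[-c_1,c_1]$. For $w\in\partial T(X)$ ending in $jk$, put
\[
\eta_w^\epsilon:=\sum_\pm\zeta_1\big((\psi_w^\epsilon)'+\xi_k^\pm\big),
\]
and define
\[
z_X:=\sum_{w\in T(X)}y_w+\sum_{w\in\partial T(X)}\sum_\epsilon\cY_{w_n}(\eta_w^\epsilon g_w^\epsilon).
\]
This is a structured sum by Theorem \ref{T:iter} and Lemma \ref{L:bdry}.

On the support of $\eta_w^\epsilon$, the phase $G_{jkl}(\beta,\cdot)+\psi_w^\epsilon$ has derivative at least $c_1$ in modulus. Each integration by parts gains a factor $h$, so $\cT_{jkl}(\eta_w^\epsilon g_w^\epsilon)=O(\kappa^{-\infty})$. By \eqref{tele}, the restriction of $f-\cA z_X$ to $\Gamma_k$ is therefore, up to $O(\kappa^{-\infty})$,
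\[
\int e^{i\kappa x\cdot\omega}\,i(\omega\cdot\nu(x)-1)\sum_{w\in\partial T(X),\,w_n=k}\ \sum_\epsilon(1-\eta_w^\epsilon)g_w^\epsilon\,d\alpha .
\]
If $|\omega\cdot\nu(x)|$ is less than a small constant, then $x\cdot\omega'$ is within $c_1/2$ of one of $\xi_k^\pm$. In that case $|x\cdot\omega'+(\psi_w^\epsilon)'|\ge c_1/2$ on the support of $1-\eta_w^\epsilon$. So, with another error $O(\kappa^{-\infty})$, we may insert in the kernel a fixed smooth cutoff that vanishes near $\omega\cdot\nu=0$. The mixed derivative of $x\cdot\omega$ has modulus $|\omega\cdot\nu|$. By H\"ormander's theorem the resulting operator has norm $O(\kappa^{-1/2})$, and Lemma \ref{L:orth} proves (i).

(ii) By (i) and Proposition \ref{P:stab}, $\|y-z_\kappa\|\le C\kappa^{(\delta-1)/2}\log\kappa$. We group the terms of $z_\kappa-\sum_{w\in T(X)}y_w$ by their last letter and by the dyadic size $1/Y$ of $\mu_w$, where $X\le Y\le\kappa$. By Lemmas \ref{L:herg} and \ref{L:orth}, each group has norm at most $CY^{(\delta-1)/2}$. Since $\delta<1$, these bounds add up to $CX^{(\delta-1)/2}$. The choice $X=1$ gives $\|y\|\le C$.

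(iii) Restricting \eqref{eq} to $\Gamma_k$ and applying $\cA_k^{-1}$, we obtain
\[
y|_{\Gamma_k}=y_k+\sum_{j\ne k}\cY_k\cG_{jk}(y|_{\Gamma_j})+e_k,\qquad\|e_k\|=O(\kappa^{-\infty}).
\]
Let $\cR_w:=\cY_{w_n}\cT_w\cG_{w_1w_2}$, and let $\cR_w$ be the identity if $|w|=1$. Successive substitution gives
\[
y=\sum_{w\in T(\kappa)}(y_w+\cR_we_{w_1})+\sum_{w\in\partial'T(\kappa)}\cR_w(y|_{\Gamma_{w_1}}).
\]
Since $\|\cR_w\|\le\kappa\,C^{|w|}\le\kappa^C$, the terms with $e_{w_1}$ are $O(\kappa^{-\infty})$.

Let $w\in\partial'T(\kappa)$. Then $\kappa\mu_w\le1$, and $G_w(\cdot,\alpha)$ and $\psi_w^+$ are both attached to $w$. By Lemmas \ref{L:sep} and \ref{L:kernel}, all $\beta$-derivatives of $e^{i\kappa(G_w-\psi_w^+)}K_w$ are bounded. As $|\cG_{w_1w_2}(y|_{\Gamma_{w_1}})|\le C\kappa$, we conclude that
\[
\cT_w\cG_{w_1w_2}(y|_{\Gamma_{w_1}})=\kappa\,(\kappa/2\pi)^{1/2}e^{i\kappa\psi_w^+}a
\]
with $a$ bounded in $C^\infty$. Lemma \ref{L:bdry} and Theorem \ref{T:iter} now give (iii).
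\end{proof}

\section{An Oscillation Preserving Galerkin Method}

In this section we build a numerical method on Theorem \ref{T:structure} and prove its convergence order.

We first describe the spline spaces. Let $S_N^m$ be the space of piecewise polynomials of degree less than $m$, with no continuity constraint, on a partition of each $\Gamma_j$ into $N$ equal arcs. For a finite nonempty set $Z\subset\Gamma_k$ we define $S_L^m(Z)$ in the same way on a graded partition. Each arc of $\Gamma_k\setminus Z$ is bisected. In each half, the knots are placed at the relative distances $(r/L)^{2m+1}$, $0\le r\le L$, from the endpoint in $Z$.

\begin{lemma}\label{L:spline}
If $\#Z\le C$ and $W$ satisfies \eqref{graded}, then $\dist(W,S_L^m(Z))\le C_mL^{-m}$ in $L^2$.
\end{lemma}
\begin{proof}
The $r$th element has length at most $C_mr^{2m}L^{-2m-1}$. For $r\ge2$, the ratio of its length to its distance from $Z$ is at most $C_m/r$. So Taylor's formula gives a pointwise error $C_mr^{-m}$, a bound that is trivial for $r=1$. Each element thus contributes at most $C_mL^{-2m-1}$ to the square of the error.
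\end{proof}

Given $0<\gamma<\gamma_*$, where $\gamma_*=\infty$ if $\delta=0$, put $d:=1/(2\gamma+1)$. Then $\delta<d<1$ and $\gamma=(1-d)/(2d)$. For an integer $N\ge2$ let
\[
d_1:=\frac{\delta+d}2,\qquad X:=\min\{N^{1/d},\kappa\},\qquad L:=\lceil N^{1-d_1/d}\rceil,
\]
and define the trial space
\[
\cV_{\kappa,N}:=S_N^m+\sum_{w\in T(C_1X)}\sum_\epsilon e^{i\kappa\phi_w^\epsilon}S_L^m(Z_w^\epsilon).
\]
Its phases and its partitions are determined by ray tracing alone. By Lemma \ref{L:count},
\[
\dim\cV_{\kappa,N}\le Cm(N+X^{d_1}L)\le CmN .
\]

If $\kappa\le N^{12/d}$, we let $y_N\in\cV_{\kappa,N}$ be the Galerkin solution of the normal equation of \eqref{eq}:
\begin{equation}\label{Gal}
(\cA y_N,\cA z)=(f,\cA z)\qquad\text{for all }z\in\cV_{\kappa,N}.
\end{equation}
This problem is Hermitian and positive definite, so it has a unique solution for all $N$ and $\kappa$. The solution minimizes the residual, and Proposition \ref{P:stab} gives
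\begin{equation}\label{quasi}
\|y-y_N\|\le C\log\kappa\min_{z\in\cV_{\kappa,N}}\|f-\cA z\|\le C\kappa\dist(y,\cV_{\kappa,N}).
\end{equation}
If $\kappa>N^{12/d}$, no linear system has to be solved. With $\mathcal P_w^\epsilon$ the orthogonal projection onto $S_L^m(Z_w^\epsilon)$, we take the amplitudes from \eqref{GO}:
\begin{equation}\label{GOsol}
y_N:=\sum_{w\in T(X)}\sum_\epsilon e^{i\kappa\phi_w^\epsilon}\mathcal P_w^\epsilon\bar W_w^\epsilon\in\cV_{\kappa,N}.
\end{equation}

\begin{theorem}\label{T:method}
Assume \eqref{NE}, and let $0<\gamma<(1-\delta)/(2\delta)$. There are $m$ and $C$, depending only on $\gamma$ and the obstacles, such that
\[
\dim\cV_{\kappa,N}\le CN\qquad\text{and}\qquad\|y-y_N\|\le CN^{-\gamma}
\]
for all $N\ge2$, all wavenumbers $\kappa\ge2$ and all directions $\theta$.
\end{theorem}
\begin{proof}
A structured sum of level $X$ has at most $CN$ terms. By Lemma \ref{L:spline}, it is within $C_mNL^{-m}$ of $\cV_{\kappa,N}$. Since $L$ is at least a positive power of $N$, we can choose $m\ge2\gamma+3$ so large that $N^{1+6/d}L^{-m}\le N^{-\gamma}$. We distinguish four cases.

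If $\kappa\le N^{1/2}$, we use only $S_N^m$. The resolvent estimate bounds the local $L^2$ norm of $U$ by $C\log\kappa$. Elliptic regularity and the trace theorem then give $\|y\|_{H^m(\Gamma)}\le C\kappa^{m+2}$. By \eqref{quasi}, the error is at most $C\kappa^{m+3}N^{-m}\le CN^{(3-m)/2}$.

If $N^{1/2}<\kappa\le N^{1/d}$, then $X=\kappa$ and $O(\kappa^{-\infty})=O(N^{-\infty})$. By Theorem \ref{T:structure}(iii) and \eqref{quasi}, the error is at most $C\kappa^2NL^{-m}+O(N^{-\infty})$.

If $N^{1/d}<\kappa\le N^{12/d}$, then $X=N^{1/d}$. Theorem \ref{T:structure}(i) and the first inequality of \eqref{quasi} give
\[
\|y-y_N\|\le C\log N\,\big(N^{-(1-\delta)/(2d)}+\kappa^{1/2}X^{d_1}L^{-m}\big).
\]
Since $\delta<d$ and $X^{d_1}\log N\le CN$, this is at most $CN^{-\gamma}$.

If $\kappa>N^{12/d}$, then Theorem \ref{T:structure}(ii), Theorem \ref{T:iter} and Lemma \ref{L:spline} give
\[
\|y-y_N\|\le C\big(X^{(\delta-1)/2}+\kappa^{(\delta-1)/2}\log\kappa+N\kappa^{-1/12}+NL^{-m}\big).
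\]
Here $N\kappa^{-1/12}\le N^{1-1/d}=N^{-2\gamma}$, and the other three terms are $O(N^{-\gamma})$.
\end{proof}

\section{Optimality Analysis}

In this last section we show that no other choice of phases improves the exponent in Theorem \ref{T:method}. The direction $\theta$ is now fixed, and the constants may depend on it.

Define
\[
E_N:=\inf\ \liminf_{\kappa\to\infty}\Big\|y-\sum_{r=1}^Ne^{i\kappa\varphi_r}B_{r,\kappa}\Big\|.
\]
The infimum is taken over all real phases $\varphi_1,\dots,\varphi_N\in C^1(\Gamma)$ and all families of amplitudes $\{B_{r,\kappa}:\kappa\ge2\}$ that are relatively compact in $L^2(\Gamma)$. This class contains the non-oscillatory amplitudes of \cite{WX}, which are bounded in a Sobolev space. It also contains uniformly bounded splines whose degrees and numbers of knots are bounded in $\kappa$, even if the knots move with $\kappa$. Only the number of phases is counted.

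\begin{theorem}\label{T:lower}
Assume \eqref{NE} and $J\ge3$. Suppose that some ray of the incident wave is reflected infinitely often and is nowhere tangent to $\Gamma$. Then
\[
cN^{-(1-\delta)/(2\delta)}\le E_N\le CN^{-(1-\delta)/(2\delta)},\qquad N\ge1 .
\]
\end{theorem}
\begin{proof}
By Theorems \ref{T:iter} and \ref{T:structure}(ii), for each fixed $Y\ge1$,
\begin{equation}\label{limit}
\limsup_{\kappa\to\infty}\Big\|y-\sum_{w\in T(Y)}\sum_\epsilon e^{i\kappa\phi_w^\epsilon}\bar W_w^\epsilon\Big\|\le CY^{(\delta-1)/2}.
\end{equation}
The sum has at most $CY^\delta$ terms. Together with $\|y\|\le C$, this proves the upper bound.

For the lower bound we first select many waves of equal strength. Let $u$ be a long initial part of the itinerary of the trapped ray, and let $\epsilon\in\{+,-\}$ be the sign for which this ray is an active ray of $\psi_u^\epsilon$. If $w$ begins with $u$, the range of $\sigma_w^\epsilon$ lies in the range of $\sigma_u^\epsilon$. The latter is an interval of length $O(\mu_u)$ that contains the direction of the trapped ray after its first reflection. We fix $u$ so long that all rays of all these fronts $\psi_w^\epsilon$ are active, have a first reflection uniformly away from tangency, and meet no obstacle before it.

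Fix $j\ne k$. Let $\Sigma\subset\Gamma_k$ be a short arc about the point nearest to $\Omega_j$, so that every ray from $\Omega_j$ to $\Sigma$ has $\omega\cdot\nu\le-c$. We join $u$, a word of $\partial T(X)$ and $jk$, inserting a letter where necessary. By Lemmas \ref{L:chain} and \ref{L:count}, this produces a set $\cW$ of at least $cX^\delta$ words with $\mu_w\asymp1/X$. We choose $X=CN^{1/\delta}$ so that $\#\cW\ge2N$. For $w\in\cW$ we drop the superscript $\epsilon$. On $\Sigma$ we have $|d\xi/dx|\asymp|\sigma_w'|\asymp\mu_w$, so \eqref{GO} gives $|\bar W_w|^2\ge c/X$ there.

We next show that these waves cannot cancel with any other term of \eqref{limit}. Suppose that $w\in\cW$, that $\bar W_{\tilde w}^{\tilde\epsilon}(x)\ne0$, and that $(\phi_{\tilde w}^{\tilde\epsilon})'(x)=\phi_w'(x)$ at some $x\in\Sigma$. The derivative of a phase is the tangential component of the direction of its ray, and both rays have $\omega\cdot\nu<0$. So the two rays arrive in the same direction. Traced backward, they agree until one of them reaches its incident line. The incident line of $w$ is unobstructed. Hence either $(\tilde w,\tilde\epsilon)=(w,\epsilon)$, or a later segment of the ray of $w$ has the direction $\theta$. By \eqref{mirror}, the direction of each such segment is strictly monotone in $x\in\Sigma$. The second alternative thus occurs for only finitely many $x$.

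Now let phases $\varphi_r$ and amplitudes $B_{r,\kappa}$ be given, and let $z_\kappa:=\sum_re^{i\kappa\varphi_r}B_{r,\kappa}$. Put
\[
\Sigma_w:=\{x\in\Sigma:\phi_w'(x)\ne\varphi_r'(x)\text{ for }1\le r\le N\},\qquad
\tau_\kappa:=\sum_{w\in\cW}1_{\Sigma_w}e^{i\kappa\phi_w}\bar W_w .
\]
For almost every $x\in\Sigma$ the numbers $\phi_w'(x)$, $w\in\cW$, are distinct, so $x$ lies in at least $N$ of the sets $\Sigma_w$. Therefore
\[
Q:=\sum_{w\in\cW}\int_{\Sigma_w}|\bar W_w|^2dx\ge cN/X\ge cN^{1-1/\delta}.
\]

If $\varphi\in C^1(\Gamma)$ is real and $B\in L^1(\Gamma)$ vanishes almost everywhere on $\{\varphi'=0\}$, then $\int e^{i\kappa\varphi}B\to0$ by the Riemann--Lebesgue lemma. The convergence is uniform for such $B$ in a compact subset of $L^1$. It follows that $\|\tau_\kappa\|^2\to Q$ and $(z_\kappa,\tau_\kappa)\to0$. For large $Y$, the inner product of $\tau_\kappa$ with the sum in \eqref{limit} tends to $Q$ for the same reason. Letting $Y\to\infty$, we obtain $(y,\tau_\kappa)\to Q$. The Cauchy--Schwarz inequality now yields
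\[
\liminf_{\kappa\to\infty}\|y-z_\kappa\|\ge Q^{1/2}\ge cN^{-(1-\delta)/(2\delta)}.\qedhere
\]
\end{proof}

We end with a comment on the hypothesis of Theorem \ref{T:lower}. It holds whenever no line of direction $\theta$ meets two obstacles. In that case the nested ranges of $\sigma_u^\epsilon$ along any infinite word have a common point, which gives the trapped ray.

Moreover, every configuration has directions for which the hypothesis holds. Take paths with more and more reflections that end with a segment from $\Omega_j$ to $\Omega_k$ and strike $\Gamma_k$ with $\omega\cdot\nu$ equal to a fixed small negative number. A limit of these paths has infinitely many past reflections. After the reflection at $\Gamma_k$ its direction is close to $D_{jk}$, hence outside every $D_{kl}$, and so it escapes. The reversed ray is an incident ray of the required kind. Thus, for every configuration of three or more obstacles satisfying \eqref{NE}, the exponent $(1-\delta)/(2\delta)$ in Theorem \ref{T:method} cannot be increased.

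\end{document}
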